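\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\link}{link}
\newcommand{\PP}{\mathcal P}
\newcommand{\lar}{\longrightarrow}

\begin{document}

\title[Stanley depth of ideals associated to graphs]
{Stanley's inequality fails for ideals associated to graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $I(G)$ and $J(G)$ be the edge ideal and the cover ideal of a graph
$G$ in a polynomial ring $R$ over any field. We construct a graph such
that $R/I(G)$ is Cohen--Macaulay of dimension four, $I(G)$ has
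regularity three, and the independence complex of $G$ is not
partitionable. Thus Stanley's inequality $\sdepth\geq\depth$ fails for
the quotient by an edge ideal. For the same graph it fails for $J(G)$,
which disproves Stanley's conjecture for monomial ideals. In both cases
the difference $\depth-\sdepth$ can grow linearly with the number of
variables. This refutes the conjecture of Katth\"an that the difference
is at most one for quotients by monomial ideals.
\end{abstract}

\maketitle

\section{Introduction}\label{section_intro}

Fix a field $K$ and a simple graph $G$ with vertex set
$V=\{1,\ldots,n\}$, and write $R:=K[x_1,\ldots,x_n]$. Two squarefree
monomial ideals are attached to $G$: the {\it edge ideal} $I(G)$,
generated by the products $x_ix_j$ over the edges of $G$, and the
{\it cover ideal} $J(G)$, the intersection of the primes $(x_i,x_j)$
over the same edges. Both are encoded by the {\it independence complex}
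$\Delta(G)$, which is the clique complex of the complement $G^c$.
Indeed, $I(G)$ is the Stanley--Reisner ideal of $\Delta(G)$, and
$\prod_{i\notin F}x_i$ belongs to $J(G)$ exactly when $F\in\Delta(G)$.
Simplicial complexes of this form are called {\it flag}.

\smallskip
Let $M$ be a monomial ideal of $R$, or the quotient of $R$ by such an
ideal. A {\it Stanley decomposition} of $M$ is a finite direct sum
decomposition of vector spaces
$$
M=\bigoplus_i m_i\,K[Z_i],
$$
where $m_i$ is a monomial, $Z_i$ is a set of variables, and
$m_iK[Z_i]$ is free over $K[Z_i]$. The {\it Stanley depth} $\sdepth M$
is the largest value of $\min_i|Z_i|$ among all such decompositions.
In 1982, Stanley \cite{Stanley82} conjectured that
\begin{equation}\label{eq_stanley}
\sdepth M\geq\depth M\,.
\end{equation}
For Cohen--Macaulay Stanley--Reisner rings, this amounts to his
earlier conjecture \cite{Stanley79} that Cohen--Macaulay complexes are
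partitionable; see \cite{HSY}. The surveys \cite{Herzog,Fakhari}
describe many classes where (\ref{eq_stanley}) holds, often taken from
ideals associated to graphs and their powers.

\smallskip
Duval, Goeckner, Klivans and Martin \cite{DGKM} found a
Cohen--Macaulay complex that is not partitionable, and
Juhnke-Kubitzke and Venturello \cite{JV} found a balanced one. As far
as we know, three questions have remained open. Does
(\ref{eq_stanley}) hold for $R/I(G)$, and in particular, is every flag
Cohen--Macaulay complex partitionable? Does (\ref{eq_stanley}) hold
when $M$ is an ideal? Is it at least true that
$\sdepth R/I\geq\depth R/I-1$ for every monomial ideal $I$? Katth\"an
\cite{Katthan} proposed a conjecture that would answer the last two
affirmatively. We answer all three in the negative.

\begin{theorem}\label{thm_main}
Let $K$ be any field.
\begin{enumerate}
\item\label{item_edge}
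There is a graph $G$ with $n=2026$ vertices such that $R/I(G)$ is
Cohen--Macaulay of dimension $4$, $\reg I(G)=3$, and $\Delta(G)$ is
balanced but not partitionable. In particular,
$$
\sdepth R/I(G)\leq 3<4=\depth R/I(G)\,.
$$
\item\label{item_cover}
For the same graph,
$$
\sdepth J(G)\leq n-3<n-2=\depth J(G)\,.
$$
\item\label{item_gap}
For every $t\geq 1$, there is a graph $G$ with $n=40402\,t$ vertices
such that $R/I(G)$ is Cohen--Macaulay and
$$
\depth M-\sdepth M\geq\frac{t}{70}
$$
for both $M=R/I(G)$ and $M=J(G)$.
\end{enumerate}
\end{theorem}

The linear order of growth in (\ref{item_gap}) is the largest
possible, since $\depth M\leq n$. The graphs do not depend on $K$, and
the proof needs no computer calculation.

\smallskip
Our argument resembles the method by which Fern\'andez-Ramos and
Gimenez \cite{FG} locate the first nonlinear syzygies of an edge
ideal. They compute one model completely, the complement of a cycle,
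and then recover its syzygies from each induced copy of it in an
arbitrary graph. Their argument uses two facts: minimal multigraded
resolutions restrict to induced subgraphs, and links in a flag complex
are induced subcomplexes. The partitions that compute Stanley depth
restrict in the same way (Lemma~\ref{lem_restriction}), and we too use
induced copies of one model.

\smallskip
One more step is needed. Our model is shellable, and it becomes an
obstruction only after three induced subcomplexes have been removed
from it. We therefore glue many copies of the model along these three
subcomplexes, so that the faces to be removed become too few to
matter. Gluing copies along a single induced subcomplex and applying
the pigeonhole principle is the idea of \cite{DGKM}. Using several
subcomplexes allows their union not to be induced, while the result
stays flag. All the unions of our three subcomplexes are clique
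complexes of chordal graphs. By Fr\"oberg's theorem they have no
nonlinear syzygies, and this is what leads to
part~(\ref{item_cover}).

\smallskip
Section~\ref{section_stanley} collects the earlier results and
translates Stanley depth into the language of partitions.
Section~\ref{section_example} is devoted to the model, which has ten
vertices. The gluing is carried out in Section~\ref{section_gluing}.
In Section~\ref{section_gap} we show that the failure accumulates
under disjoint unions of graphs, and we close the paper with the proof
of Theorem~\ref{thm_main}.

\section{Stanley's conjecture and its later
refinements}\label{section_stanley}

We first fix some terminology. The empty set counts as a face of our
simplicial complexes. We write $K[\Delta]$ for the Stanley--Reisner
ring of $\Delta$, and $\Delta_W$ for the subcomplex induced on a set
$W$ of vertices. A complex of dimension $k-1$ is {\it balanced} if its
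graph has a proper coloring with $k$ colors.

\begin{definition}
For finite sets $A\subseteq B$, the {\it interval} with {\it bottom}
$A$ and {\it top} $B$ is $[A,B]:=\{F;\ A\subseteq F\subseteq B\}$. An
{\it interval partition} of a family of finite sets is an expression
of that family as a disjoint union of intervals. A pure simplicial
complex is {\it partitionable} if it has an interval partition in
which every top is a facet.
\end{definition}

Herzog, Vladoiu and Zheng showed that Stanley depth can be read from
interval partitions. In our setting their result is the following. The
second formula is obtained by taking complements, which exchanges tops
and bottoms.

\begin{theorem}[\cite{HVZ}]\label{thm_hvz}
Let $G$ be a graph with $n$ vertices and at least one edge. With $\PP$
running over the interval partitions of $\Delta(G)$,
$$
\sdepth R/I(G)=\max_{\PP}\min_{[A,B]\in\PP}|B|\,,\qquad
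\sdepth J(G)=n-\min_{\PP}\max_{[A,B]\in\PP}|A|\,.
$$
\end{theorem}

The depth of $J(G)$ is given by Terai's duality theorem together with
the Auslander--Buchsbaum formula.

\begin{theorem}[\cite{Terai}]\label{thm_terai}
If $G$ has $n$ vertices and at least one edge, then
$\depth J(G)=n-\reg R/I(G)$.
\end{theorem}

The closest earlier results are the following two. Recall that the
{\it Betti poset} of a monomial ideal is the set of multidegrees in
its minimal free resolution, ordered by divisibility.

\begin{theorem}[\cite{DGKM,JV}]\label{thm_dgkm}
There are $3$-dimensional Cohen--Macaulay complexes that are not
partitionable, and some of them are balanced.
\end{theorem}

\begin{theorem}[\cite{Katthan}]\label{thm_katthan}
Suppose that, for monomial ideals $I$ in any number $n$ of variables,
$n-\sdepth I$ and $n-\sdepth R/I$ depend only on the isomorphism type
of the Betti poset of $I$. Then $\sdepth I\geq\depth I$ and
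$\sdepth R/I\geq\depth R/I-1$ for every monomial ideal $I$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm_main} is related to the earlier work as follows.
\begin{itemize}
\item
Part~(\ref{item_edge}) strengthens Theorem~\ref{thm_dgkm}, whose proof
we do not assume, by making the complex flag.
\item
Parts~(\ref{item_cover}) and (\ref{item_gap}) contradict the two
conclusions of Theorem~\ref{thm_katthan}. Its hypothesis, which is the
conjecture of \cite{Katthan}, is therefore false.
\item
The regularity in part~(\ref{item_cover}) cannot be lowered. If
$\reg I(G)=2$, then $G^c$ is chordal by Fr\"oberg's theorem
\cite{Froberg}. Order the vertices so that the earlier neighbors of
each vertex $i$ in $G^c$ form a clique $E_i$. The intervals
$[\emptyset,\emptyset]$ and $[\{i\},E_i\cup\{i\}]$ partition
$\Delta(G)$, and so $\sdepth J(G)\geq n-1=\depth J(G)$.
\end{itemize}
\end{remark}

The next observation plays the role that the restriction theorem for
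resolutions of Gasharov, Hibi and Peeva \cite{GHP} plays in \cite{FG}.

\begin{lemma}\label{lem_restriction}
Let $\PP$ be an interval partition of a simplicial complex $\Delta$,
let $W$ be a set of vertices, and let $F$ be a face disjoint from $W$.
The intervals $[A\cap W,B\cap W]$, taken over those $[A,B]\in\PP$ with
$A\setminus W\subseteq F\subseteq B$, form an interval partition of
$\link(F,\Delta)_W$.
\end{lemma}

\begin{proof}
For $E\subseteq W$, the set $E\cup F$ belongs to $[A,B]$ if and only
if $A\setminus W\subseteq F\subseteq B$ and $E\in[A\cap W,B\cap W]$.
This happens for exactly one $[A,B]\in\PP$ when $E\cup F\in\Delta$,
and for none otherwise.
\end{proof}

\section{An example where the obstruction can be checked by
hand}\label{section_example}

Let $P$ be the graded poset with ten elements whose four levels, from
the lowest to the highest, are
$$
\{a,a'\},\qquad\{b,b',u\},\qquad\{c,c',v\},\qquad\{d,d'\},
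$$
and whose cover relations are
\begin{gather*}
a<b,b',u\,;\qquad a'<b\,;\qquad b<c,c'\,;\qquad b'<c,v\,;\\
u<c',v\,;\qquad c<d,d'\,;\qquad c'<d\,;\qquad v<d\,.
\end{gather*}
Let $X$ be the complex of chains of $P$. It is flag, and we write its
faces as words. It has eleven facets, listed in (\ref{eq_shelling})
below. Consider the three sets
\begin{gather*}
W_1:=\{a,b,b',d',u,v\},\qquad W_2:=\{a,b',c',d,u,v\},\\
W_3:=\{a',c,c',d,u,v\}.
\end{gather*}
The involution
$$
\iota:\quad a\leftrightarrow d,\quad a'\leftrightarrow d',\quad
b\leftrightarrow c,\quad b'\leftrightarrow c',\quad
u\leftrightarrow v
$$
reverses the order of $P$, exchanges $W_1$ and $W_3$, and preserves
$W_2$.

\smallskip
For nonempty $L\subseteq\{1,2,3\}$, set
$$
Y_L:=\bigcup_{j\in L}X_{W_j}\qquad\hbox{and}\qquad
M_L:=\ker\,(K[X]\lar K[Y_L])\,.
$$
Set also $M_\emptyset:=K[X]$. Finally, let
$Q:=X\setminus Y_{\{1,2,3\}}$ be the family of faces of $X$ that are
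contained in none of $W_1,W_2,W_3$.

\begin{proposition}\label{prop_example}
With these notations\,{\rm:}
\begin{enumerate}
\item\label{item_cm}
Each $M_L$ has depth $4$ and regularity at most $2$, and
$\reg M_\emptyset=2$.
\item\label{item_nopartition}
Every interval partition of $Q$ contains an interval whose top has at
most $3$ elements, and an interval whose bottom has at least $3$
elements.
\end{enumerate}
\end{proposition}

The family $Q$ is modeled on a relative complex with five facets that
appears in \cite{DGKM}, and part~(\ref{item_nopartition}) is proved by
a chain of forced choices of the kind used there.

\smallskip
For part~(\ref{item_cm}) we use the standard bounds attached to an
exact sequence $0\to M'\to M\to M''\to 0$ of graded modules:
\begin{equation}\label{eq_bounds}
\begin{split}
\depth M'&\geq\min\{\depth M,\ \depth M''+1\},\\
\reg M'&\leq\max\{\reg M,\ \reg M''+1\}.
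\end{split}
\end{equation}
The bound on regularity in the next lemma is a case of Fr\"oberg's
theorem.

\begin{lemma}\label{lem_chordal}
Let $Y$ be a complex with facets $F_1,\ldots,F_k$, each with at least
three vertices. Assume that, for $i\geq 2$, the set
$F_i\cap(F_1\cup\cdots\cup F_{i-1})$ is contained in $F_{i-1}$ and has
at least two elements. Then $\depth K[Y]\geq 3$ and $\reg K[Y]\leq 1$.
\end{lemma}

\begin{proof}
The ring $K[F]$ of the simplex on a set $F$ is a polynomial ring, of
depth $|F|$ and regularity $0$. This settles the case $k=1$. For
$k\geq 2$, let $Y'$ be generated by $F_1,\ldots,F_{k-1}$. It meets the
simplex on $F_k$ in the simplex on $F_k\cap F_{k-1}$, so there is an
exact sequence
$$
0\lar K[Y]\lar K[Y']\oplus K[F_k]\lar K[F_k\cap F_{k-1}]\lar 0\,.
$$
Now apply (\ref{eq_bounds}) and induction on $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_example}]
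(\ref{item_cm}): The following order of the facets of $X$ is a
shelling. Under each facet we give its unique minimal face that lies
in no earlier facet.
\begin{equation}\label{eq_shelling}
\begin{gathered}
\begin{array}{|c|c|c|c|c|c|}\hline
abcd&a'bcd&abcd'&a'bcd'&ab'cd&ab'cd'\\\hline
\emptyset&a'&d'&a'd'&b'&b'd'\\\hline
\end{array}\\
\begin{array}{|c|c|c|c|c|}\hline
abc'd&a'bc'd&ab'vd&auvd&auc'd\\\hline
c'&a'c'&v&u&uc'\\\hline
\end{array}
\end{gathered}
\end{equation}
Hence $K[X]$ is Cohen--Macaulay of dimension $4$ with $h$-vector
$(1,6,4)$, and its regularity is $2$.

\smallskip
Next, consider the two sequences of faces
\begin{gather}
abd',\quad ab'd',\quad ab'v,\quad auv,\quad uvd,\quad uc'd,\quad
a'c'd,\quad a'cd\,;\label{eq_seq1}\\
abd',\quad ab'd',\quad ab'vd,\quad auvd,\quad auc'd,\quad
a'c'd,\quad a'cd\,.\label{eq_seq2}
\end{gather}
Both satisfy the hypothesis of Lemma~\ref{lem_chordal}, and so does
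any block of consecutive terms in either of them. The facets of
$X_{W_1}$ are the first four terms of (\ref{eq_seq1}), those of
$X_{W_3}$ are the last four, and those of $Y_{\{1,3\}}$ are all eight.
The facets of $X_{W_2}$ are the three middle terms of (\ref{eq_seq2}).
Those of $Y_{\{1,2\}}$, $Y_{\{2,3\}}$ and $Y_{\{1,2,3\}}$ are,
respectively, its first five terms, its last five terms, and all
seven.

Thus $\depth K[Y_L]\geq 3$ and $\reg K[Y_L]\leq 1$ for every nonempty
$L$. The claim follows from (\ref{eq_bounds}) applied to
$0\to M_L\to K[X]\to K[Y_L]\to 0$.

\medskip
(\ref{item_nopartition}): Every facet of $X$ through $u$ or $v$ is
contained in $W_2$. Therefore $Q=X'\setminus Y'$, where $X'$ is
generated by the first eight facets in (\ref{eq_shelling}), and $Y'$
is the strip of six triangles
\begin{equation}\label{eq_strip}
abd',\quad ab'd',\quad ab'd,\quad ac'd,\quad a'c'd,\quad a'cd\,.
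\end{equation}
The numbers of faces with $0,1,2,3,4$ vertices are $(1,8,21,22,8)$ for
$X'$ and $(1,8,13,6,0)$ for $Y'$. So $Q$ has $32$ elements: eight
facets, sixteen triangles, and the eight edges
\begin{equation}\label{eq_edges}
ac,\quad bc,\quad bd,\quad b'c,\quad cd',\quad bc',\quad a'b,\quad
a'd'\,.
\end{equation}

In an interval partition of $Q$, each of the eight edges is a bottom
and each of the eight facets is a top. If all the tops have four
elements, or if all the bottoms have at most two, then there are
exactly eight intervals. In either case they are the intervals
$[e(F),F]$ for some bijection $e$ from the facets onto the edges
(\ref{eq_edges}). We show that no such partition exists. Each triangle
named below contains one of the edges (\ref{eq_edges}), and hence
belongs to $Q$.
\begin{itemize}
\item
The only facet containing $a'cd'$ is $a'bcd'$, and the same holds for
$a'bd'$. Both triangles must lie in the interval of that facet, so
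$e(a'bcd')=a'd'$.
\item
The only facet containing $b'cd$ is $ab'cd$, and the only edge of $Q$
in $b'cd$ is $b'c$. So $e(ab'cd)=b'c$.
\item
The only facet containing $b'cd'$ is $ab'cd'$. The edges of $Q$ in
$b'cd'$ are $b'c$, which is already used, and $cd'$. So
$e(ab'cd')=cd'$.
\item
The facets containing $bcd'$ are $abcd'$ and $a'bcd'$. By the first
step, $bcd'$ is not in the interval of the second one, so it is in the
interval of the first. The edges of $Q$ in $bcd'$ are $cd'$, which is
already used, and $bc$. So $e(abcd')=bc$.
\end{itemize}
The involution $\iota$ preserves $Q$, fixes the edge $bc$, and sends
$abcd'$ to $a'bcd$. The same argument therefore gives $e(a'bcd)=bc$.
This contradicts the injectivity of $e$.
\end{proof}

\section{Gluing along induced subgraphs}\label{section_gluing}

Fix an integer $N\geq 2$ and write $[N]:=\{1,\ldots,N\}$. For a face
$\sigma$ of $X$, set
$$
C(\sigma):=\{j\in\{1,2,3\};\ \sigma\not\subseteq W_j\}\,.
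$$
Then $C(\sigma)=\bigcup_{x\in\sigma}C(x)$, and $\sigma\in Q$ if and
only if $C(\sigma)=\{1,2,3\}$. On vertices, the values are
$$
\begin{array}{|c|c|c|c|c|c|}\hline
x&u,\,v&a,\,b'&c',\,d&b,\,d'&a',\,c\\\hline
C(x)&\emptyset&\{3\}&\{1\}&\{2,3\}&\{1,2\}\\\hline
\end{array}
$$

\begin{definition}\label{def_graph}
Let $H_N$ be the graph whose vertices are the pairs $(x,f)$ with
$x\in P$ and $f:C(x)\to[N]$. Two vertices $(x,f)$ and $(y,g)$ are
adjacent when $x$ and $y$ are distinct and comparable in $P$, and $f$
and $g$ agree on $C(x)\cap C(y)$. Set $G_N:=H_N^c$, and let
$\Delta_N:=\Delta(G_N)$ be the clique complex of $H_N$.
\end{definition}

The graph $G_N$ has $4N^2+4N+2$ vertices. Partial functions that agree
pairwise have a common extension to the union of their domains. Hence
the faces of $\Delta_N$ correspond bijectively to the pairs
$$
(\sigma,f),\qquad\sigma\in X,\quad f:C(\sigma)\to[N]\,.
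$$
We call $\sigma$ the {\it type} of the face. One has
$(\sigma,f)\subseteq(\tau,g)$ exactly when $\sigma\subseteq\tau$ and
$g$ extends $f$. In particular, $\Delta_N$ has dimension $3$, and the
four levels of $P$ give a coloring that makes it balanced.

\smallskip
For $p\in[N]^3$, regarded as a function on $\{1,2,3\}$, the faces
$(\sigma,p|_{C(\sigma)})$ form an induced subcomplex $X_p$ of
$\Delta_N$ isomorphic to $X$. These $N^3$ copies cover $\Delta_N$. Two
copies whose indices differ only in position $j$ meet along $X_{W_j}$.
This is the basic construction from the theory of reflection groups,
for a product of three groups of order $N$ with mirrors $X_{W_j}$. The
decomposition in the next result is the analogue for face rings of
Davis's formula \cite{Davis} for the homology of such a space.

\begin{proposition}\label{prop_decomposition}
Let $S:=K[y_x;\ x\in P]$ act on $K[\Delta_N]$ by sending $y_x$ to the
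sum $\theta_x$ of the variables indexed by the vertices of type $x$.
Then, as graded $S$-modules,
$$
K[\Delta_N]\ \cong\bigoplus_{L\subseteq\{1,2,3\}}
M_L^{\,\oplus(N-1)^{|L|}}\,.
$$
\end{proposition}

\begin{proof}
Let $E$ be the space of functions $[N]^3\to K$. For
$C\subseteq\{1,2,3\}$, let $E_C\subseteq E$ be the subspace of
functions that depend only on the coordinates in $C$. The restriction
maps $K[\Delta_N]\to K[X_p]\cong K[X]$ send $\theta_x$ to $y_x$.
Together they define a graded $S$-linear map
$$
\Phi:K[\Delta_N]\lar\prod_{p\in[N]^3}K[X]=K[X]\otimes_KE\,.
$$

A face of $\Delta_N$ has at most one vertex of each type. So the
nonzero monomials of $K[\Delta_N]$ correspond to the pairs $(m,f)$,
where $m$ is a nonzero monomial of $K[X]$, with support $\sigma(m)$,
and $f:C(\sigma(m))\to[N]$. The map $\Phi$ sends $(m,f)$ to
$m\otimes 1_f$, where $1_f$ is the indicator function of the set of
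all $p$ that extend $f$. For fixed $m$, these indicator functions form
a basis of $E_{C(\sigma(m))}$. Hence $\Phi$ is injective, and its
image is $\bigoplus_m m\otimes E_{C(\sigma(m))}$.

\smallskip
Choose a basis $\varphi_1,\ldots,\varphi_N$ of the space of functions
$[N]\to K$ such that $\varphi_1$ is the constant function $1$. For
$\mathbf i=(i_1,i_2,i_3)\in[N]^3$, set
$$
\varphi_{\mathbf i}:=\varphi_{i_1}\otimes\varphi_{i_2}\otimes
\varphi_{i_3}\qquad\hbox{and}\qquad
L(\mathbf i):=\{j;\ i_j\neq 1\}\,.
$$
The $\varphi_{\mathbf i}$ form a basis of $E$, and those with
$L(\mathbf i)\subseteq C$ form a basis of $E_C$. On the other hand,
$M_L$ is spanned by the monomials $m$ such that
$L\subseteq C(\sigma(m))$. The image of $\Phi$ is therefore
$\bigoplus_{\mathbf i}M_{L(\mathbf i)}\otimes\varphi_{\mathbf i}$.
Each set $L$ equals $L(\mathbf i)$ for exactly $(N-1)^{|L|}$ indices
$\mathbf i$.
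\end{proof}

\begin{theorem}\label{thm_cm}
The ring $K[\Delta_N]$ is Cohen--Macaulay of dimension $4$ and has
regularity $2$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop_decomposition}, $K[\Delta_N]$ is a finitely
generated $S$-module. So the linear forms $\theta_x$ generate an ideal
that is primary to the graded maximal ideal of $K[\Delta_N]$. It
follows that $K[\Delta_N]$ has the same graded local cohomology over
$S$ as over its own polynomial ring, and hence the same depth and
regularity. These are $4$ and $2$ by
Propositions~\ref{prop_decomposition} and
\ref{prop_example}~(\ref{item_cm}).
\end{proof}

We turn to the partitions of $\Delta_N$. For $p\in[N]^3$, let
$Q_p:=\{(\sigma,p);\ \sigma\in Q\}$ be the copy of $Q$ inside $X_p$.
The families $Q_p$ are pairwise disjoint. Moreover, any face of
$\Delta_N$ that contains a member of $Q_p$ is itself in $Q_p$, because
its function must extend $p$. Given an interval partition $\PP$ of
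$\Delta_N$, we say that $p$ is {\it clean} if $Q_p$ is a union of
intervals of $\PP$.

\begin{theorem}\label{thm_clean}
For every interval partition $\PP$ of $\Delta_N$, at least
$N^3-21N^2-6N-1$ indices $p$ are clean. In particular, if $N\geq 22$,
then $\PP$ contains an interval whose top has at most $3$ elements,
and an interval whose bottom has at least $3$ elements.
\end{theorem}

\begin{proof}
Suppose that $p$ is not clean. Then some $[A,B]\in\PP$ meets $Q_p$
without being contained in it. Since $Q_p$ is closed under passing to
larger faces, $B\in Q_p$ and $A\notin Q_p$. The type of $B$ belongs to
$X'$, and hence so does the type of $A$. The type of $A$ is not in
$Q$, for otherwise $A\subseteq B$ would give $A\in Q_p$. So it is a
face of the strip $Y'$ in (\ref{eq_strip}).

The bottom $A$ determines its interval, and the top of that interval
determines $p$. The number of indices that are not clean is thus at
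most the number of faces of $\Delta_N$ with type in $Y'$.

\smallskip
There are $N^{|C(\sigma)|}$ faces of type $\sigma$. Among the $28$
faces $\sigma$ of $Y'$, the empty face has $|C(\sigma)|=0$, the six
faces $a,b',ab',c',d,c'd$ have $|C(\sigma)|=1$, and the remaining $21$
have $|C(\sigma)|=2$. The total is $21N^2+6N+1$, which proves the
first assertion.

\smallskip
For $N=22$ this total is $10297$, whereas $N^3=10648$. So a clean
index $p$ exists for $N=22$, and a fortiori for larger $N$. For such a
$p$, the restriction of $\PP$ to the induced copy $X_p$ contains an
interval partition of $Q_p$ made of whole intervals of $\PP$.
Proposition~\ref{prop_example}~(\ref{item_nopartition}) applies to it.
\end{proof}

\begin{remark}
The complex $\Delta_N$ has $8N^3+3N^2$ facets. By
Theorem~\ref{thm_cm}, its $h$-vector has only three nonzero entries.
For $N=22$ it is $(1,\,2022,\,84613)$. We have not tried to minimize
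the number of vertices.
\end{remark}

\section{The size of the gap}\label{section_gap}

The independence complex of the disjoint union of $t$ copies of a
graph $G$ is the join $\Delta(G)^{*t}$ of $t$ copies of $\Delta(G)$. A
partition of a join need not be a product of partitions, so the
defects of the factors do not simply add up. They do add up on
average. Given an interval partition and a face $F$, we write
$[A_F,B_F]$ for the interval that contains $F$.

\begin{theorem}\label{thm_gap}
Let $N=100$ and $t\geq 1$. Every interval partition of $\Delta_N^{*t}$
contains an interval whose top has at most $4t-t/70$ elements, and an
interval whose bottom has at least $2t+t/70$ elements.
\end{theorem}

This will follow from the next lemma. Its proof is an averaging
argument of the kind familiar from direct sum theorems in complexity
theory.

\begin{lemma}\label{lem_average}
Let $\Omega$ be a nonempty set of faces of a simplicial complex
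$\Delta$, and let $\alpha,\beta$ be real numbers. Assume that every
interval partition of $\Delta$ satisfies
$$
\frac{1}{|\Omega|}\sum_{F\in\Omega}|A_F|\geq\alpha
\qquad\hbox{and}\qquad
\frac{1}{|\Omega|}\sum_{F\in\Omega}|B_F|\leq\beta\,.
$$
Then every interval partition of $\Delta^{*t}$ has a bottom with at
least $t\alpha$ elements and a top with at most $t\beta$ elements.
\end{lemma}

\begin{proof}
Let $V_1,\ldots,V_t$ be the vertex sets of the factors, and let $\PP$
be an interval partition of $\Delta^{*t}$. Choose $F_1,\ldots,F_t$
independently and uniformly from the copies of $\Omega$ in the $t$
factors. Let $[A,B]\in\PP$ be the interval containing
$F_1\cup\cdots\cup F_t$.

Fix $i$, and fix the faces $F_j$ for $j\neq i$. The link of
$\bigcup_{j\neq i}F_j$, restricted to $V_i$, is the $i$th copy of
$\Delta$. By Lemma~\ref{lem_restriction}, $\PP$ induces an interval
partition of this copy, in which the interval containing $F_i$ is
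$[A\cap V_i,B\cap V_i]$. By hypothesis, the average over $F_i$ of
$|A\cap V_i|$ is at least $\alpha$, and that of $|B\cap V_i|$ is at
most $\beta$.

Now average over the other faces and sum over $i$. The expected value
of $|A|$ is at least $t\alpha$, and that of $|B|$ is at most $t\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_gap}]
Take $\Omega:=\bigcup_pQ_p$, which has $32N^3$ elements, and let $\PP$
be an interval partition of $\Delta_N$. By
Proposition~\ref{prop_example}~(\ref{item_nopartition}), for each
clean index $p$ there is a face $F\in Q_p$ with $|B_F|\leq 3$, and
there is one with $|A_F|\geq 3$. Every top has at most four elements,
so Theorem~\ref{thm_clean} gives
\begin{equation}\label{eq_tops}
\sum_{F\in\Omega}(4-|B_F|)\geq N^3-21N^2-6N-1\,.
\end{equation}

In the corresponding sum for the bottoms, a term $|A_F|-2$ is negative
only when $|A_F|\leq 1$. The interval with empty bottom has at most
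$16$ elements, so it contributes at least $-32$. An interval whose
bottom is a vertex has at most $8$ elements, so it contributes at
least $-8$. If such an interval meets $\Omega$, its bottom is one of
the $4N^2+4N$ vertices whose type is neither $u$ nor $v$. Subtracting
these losses from the number of clean indices, we get
\begin{equation}\label{eq_bottoms}
\sum_{F\in\Omega}(|A_F|-2)\geq N^3-53N^2-38N-33\,.
\end{equation}

For $N=100$, the right-hand sides of (\ref{eq_tops}) and
(\ref{eq_bottoms}) are $789399$ and $466167$. Both exceed
$|\Omega|/70=32\cdot 10^6/70$. Lemma~\ref{lem_average} thus applies
with $\alpha=2+1/70$ and $\beta=4-1/70$.
\end{proof}

\begin{remark}\leavevmode
\begin{enumerate}
\item
Let $\Delta$ be any Cohen--Macaulay complex of dimension $k-1$ that is
not partitionable, and let $|\Delta|$ be its number of faces.
Lemma~\ref{lem_average} applies with $\Omega=\Delta$, $\alpha=0$ and
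$\beta=k-1/|\Delta|$. So the gap for quotient rings is also unbounded
on the joins of the complexes in Theorem~\ref{thm_dgkm}. This argument
alone gives nothing for edge ideals, nor for ideals regarded as
modules.
\item
Garsia \cite{Garsia} conjectured that the order complex of a
Cohen--Macaulay poset is partitionable. We do not settle this special
case of the flag question. Although $X$ is an order complex, the
relation that $P$ induces on the vertices of $H_N$ is not transitive:
$(b,f)$ and $(d',h)$ can have a common neighbor of type $c$ while
$f(3)\neq h(3)$.
\end{enumerate}
\end{remark}

It remains to assemble these results.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
(\ref{item_edge}): Take $G:=G_{22}$, which has
$4\cdot 22^2+4\cdot 22+2=2026$ vertices. Its independence complex is
balanced of dimension $3$. By Theorem~\ref{thm_cm}, $R/I(G)$ is
Cohen--Macaulay of dimension $4$ and $\reg I(G)=3$. By
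Theorem~\ref{thm_clean}, every interval partition of $\Delta(G)$ has a
top with at most three elements. Hence $\Delta(G)$ is not
partitionable, and $\sdepth R/I(G)\leq 3$ by Theorem~\ref{thm_hvz}.

\smallskip
(\ref{item_cover}): Theorems~\ref{thm_terai} and \ref{thm_cm} give
$\depth J(G)=n-2$. By Theorem~\ref{thm_clean}, every interval
partition of $\Delta(G)$ has a bottom with at least three elements.
Hence $\sdepth J(G)\leq n-3$ by Theorem~\ref{thm_hvz}.

\smallskip
(\ref{item_gap}): Let $G$ be the disjoint union of $t$ copies of
$G_{100}$, so that $n=40402\,t$. The ring $R/I(G)$ is the tensor
product over $K$ of $t$ copies of $K[\Delta_{100}]$. It is therefore
Cohen--Macaulay of dimension $4t$ and has regularity $2t$, and
$\depth J(G)=n-2t$ by Theorem~\ref{thm_terai}. Finally,
Theorems~\ref{thm_gap} and \ref{thm_hvz} give
$$
\sdepth R/I(G)\leq 4t-\frac{t}{70}\qquad\hbox{and}\qquad
\sdepth J(G)\leq n-2t-\frac{t}{70}\,.\qedhere
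$$
\end{proof}

\end{document}
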